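\documentclass[12pt,a4paper]{article}
\usepackage{enumerate}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{corol}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\newtheorem{claim}{Claim}

\def\Rr{\mathbf{R}}
\def\Hh{\mathbf{H}}
\def\cale{\mathcal{E}}
\def\cald{\mathcal{D}}
\def\call{\mathcal{L}}
\let\epsi\varepsilon
\def\Ric{\mathrm{Ric}}
\def\Rm{\mathrm{Rm}}
\def\vol{\mathrm{vol}}
\def\Id{\mathrm{Id}}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\length}{length}

\begin{document}

\title{Long time behaviour of Ricci flow on hyperbolic 3-manifolds of infinite volume}
\author{Claude}
\date{Autonomous unpublished manuscript}
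\maketitle

\begin{abstract}
Let $(M,h)$ be a hyperbolic $3$-manifold of infinite volume and positive injectivity radius. We prove that the normalised Ricci flow with bubbling-off, started from any smooth $L^2$ perturbation of $h$, however large, has finitely many singular times and converges exponentially fast to a metric isometric to $h$. If $M$ is allowed finitely many rank two cusps, we obtain convergence in the pointed topology. As an application, on a hyperbolisable $3$-manifold with boundary of higher genus, the flow carries every asymptotically Poincar\'e--Einstein metric to the hyperbolic metric with the same conformal infinity.
\end{abstract}

\section{Introduction}

By a \emph{hyperbolic} $3$-manifold we mean a complete Riemannian $3$-manifold $(M,h)$ of sectional curvature $-1$. For any metric $g$ we set $E=\Ric+2g$ and $S=\tr E=R+6$. Hyperbolic metrics are the complete fixed points of the \emph{normalised Ricci flow}
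\begin{equation}\label{eq:flow}
\partial_t g=-2E.
\end{equation}
When $M$ is closed, G.~Perelman's work \cite{Per2} shows that the flow with surgery converges to $h$, up to diffeomorphism, from every initial metric. L.~Bessi\`eres, G.~Besson and S.~Maillot \cite{BBM} asked whether the flow also converges to a hyperbolic metric on the interior of a compact manifold $N$ with nonempty boundary. They proved that it does when $\partial N$ consists of tori and the initial metric is \emph{cusp-like}, that is, asymptotic in each end and in every $C^k$-norm to a metric homothetic to a rank two cusp.

If $\partial N$ has a component of genus at least $2$, the hyperbolic metrics given by Thurston's theorem have infinite volume, and two basic tools are lost. One is the normalised volume, whose monotonicity forces the thick part to become hyperbolic. The other is Mostow rigidity, which prevents the thick part from drifting and identifies the limit. In this paper we settle the convergence question in this situation, for the following class of initial metrics.

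\begin{defi}\label{def:adm}
Let $(M,h)$ be a hyperbolic $3$-manifold. A smooth metric $g$ on $M$ is \emph{admissible} if it is bilipschitz to $h$ and $\nabla_h^j(g-h)\in L^2\cap L^\infty$ for all $j\ge0$. We say that $(M,h)$ has \emph{bounded geometry outside rank two cusps} if its injectivity radius is bounded away from zero on the complement $M_0$ of finitely many (possibly zero) rank two cusp neighbourhoods.
\end{defi}

No smallness, symmetry or sign of curvature is required. For instance, every metric which equals $h$ outside a compact set is admissible. The condition on $(M,h)$ holds for $\Hh^3$, for geometrically finite manifolds without rank one cusps, and for all covers of closed hyperbolic manifolds. It thus allows degenerate ends and infinitely generated fundamental groups.

\begin{theo}\label{thm:main}
Let $(M,h)$ be a hyperbolic $3$-manifold of infinite volume with bounded geometry outside rank two cusps, and let $g_0$ be an admissible metric. Then there is a normalised Ricci flow with bubbling-off $g(\cdot)$ on $M$, defined on $[0,\infty)$, with $g(0)=g_0$ and the following properties.
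\begin{enumerate}[(i)]
\item For large $t$ there are $C^1$ maps $F_t:M\to M$, homotopic to the identity, such that for every $\iota>0$ the restriction of $F_t$ to $\{\inj_h>\iota\}$ is eventually an embedding, and $F_t^*g(t)\to h$ uniformly on this set. For every $p\in M$, $(M,g(t),F_t(p))$ converges smoothly to $(M,h,p)$ in the pointed topology.
\item If $M$ has no cusps, then $g(\cdot)$ has finitely many singular times. There is an admissible metric $g_\infty$, isometric to $h$ by a diffeomorphism homotopic to the identity, such that for all $j\ge0$
$$\|\nabla_h^j(g(t)-g_\infty)\|_{L^2\cap L^\infty}\le C_je^{-t}.$$
\end{enumerate}
\end{theo}

Let $N$ be a compact, irreducible, atoroidal $3$-manifold with a boundary component of genus at least $2$. By Thurston's theorem and Ahlfors--Bers theory (see \cite{Kap}), each conformal structure $c$ on the nontoral part of $\partial N$ is the conformal infinity of a geometrically finite hyperbolic metric $h_c$ on the interior of $N$, whose only cusps are the toral ends. A metric $g$ is \emph{conformally compact} at a boundary component with defining function $x$ if $x^2g$ extends smoothly to it as a metric.

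\begin{corol}\label{cor:cc}
Let $N$ be as above. Let $g_0$ be a metric on its interior which is cusp-like at the toral ends, is conformally compact at the other ends with conformal infinity $c$, and satisfies $\int|\Ric+2g_0|^2<\infty$. Then the conclusions of Theorem~\ref{thm:main} hold with $h=h_c$.
\end{corol}

The existence of $h$ is an input in our argument, so we do not obtain a new proof of Thurston's theorem. We do not treat rank one cusps, and in the presence of rank two cusps we do not bound the number of singular times.\\

We recall what was known about convergence in infinite volume. For surfaces there is a global result, due to G.~Giesen and P.~Topping \cite{GT}. In dimension at least $3$, small perturbations of hyperbolic space were treated by H.~Li and H.~Yin \cite{LY}, by O.~Schn\"urer, F.~Schulze and M.~Simon \cite{SSS}, and by R.~Bamler \cite{Bam}. K.~Kr\"oncke and L.~Yudowitz \cite{KY} characterised the Poincar\'e--Einstein metrics which are stable under small perturbations. E.~Bahuaud and E.~Woolgar \cite{BW} proved convergence for a class of rotationally symmetric metrics, and this was extended to nearby metrics in \cite{BGIM}. To our knowledge, Theorem~\ref{thm:main} is new already for compactly supported perturbations of $\Hh^3$.

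The proof has three ingredients. The first is a monotone energy, related to the volume-renormalised mass and entropy of M.~Dahl, K.~Kr\"oncke and S.~McCormick \cite{DKM}. It is nonnegative because $M$ is a geometric limit of closed hyperbolic manifolds, to which Perelman's volume inequality applies. The second is a linear isoperimetric inequality for loops in the thick part, uniform in time. It lets us run R.~Hamilton's minimal disk argument \cite{Ham} without knowing that hyperbolic pieces persist. The third replaces Mostow rigidity. For a metric with curvature close to $-1$, we bound the $L^2$ defect of the natural map of G.~Besson, G.~Courtois and S.~Gallot \cite{BCG} by the $H^1$-norm of $E$, with a universal constant. The closest results are the pinching theorems of G.~Tian and of U.~Hamenst\"adt and F.~J\"ackel (see \cite{HJ}). They give $C^2$-closeness, but require an integral of $|E|^2$ to be small and impose conditions on the thin part; we can assume neither. Natural maps were applied to almost hyperbolic $3$-manifolds in \cite{HV}.\\

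In Section~2 we construct the flow and the energy. Section~3 shows that the thick part becomes hyperbolic, and Section~4 that the hyperbolic limits are incompressible. The rigidity theorem is proved in Section~5. Section~6 contains the proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:cc}.

\emph{Every $3$-manifold below is connected and oriented.}

\section{Ricci flow with bubbling-off in infinite volume}

\subsection{Definition and known properties}\label{sec:known}

We use the Ricci flow with bubbling-off of \cite{B3MP}, as extended to open manifolds in \cite[Section~2]{BBM}. If $\bar g(\cdot)$ is such a flow, we call $g(t)=e^{-4t}\bar g((e^{4t}-1)/4)$ a \emph{normalised Ricci flow with bubbling-off}. This is a left continuous family of metrics on a fixed manifold. It solves \eqref{eq:flow} away from a discrete set of \emph{singular times}, at which it has a right limit $g_+(t)\le g(t)$. A subset of spacetime is \emph{unscathed} if $g(\cdot)$ is smooth on it. We write $B(x,t,r)$ for a ball of $g(t)$.

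Let $(M,h)$ and $g_0$ be as in Theorem~\ref{thm:main}. The universal cover of $(M,g_0)$ is diffeomorphic to $\Rr^3$ and has bounded geometry. Up to a parabolic rescaling, \cite[Theorem~2.17 and Addendum~2.19]{BBM} give an equivariant flow on it, hence a flow $g(\cdot)$ on $M$ with $g(0)=g_0$. The construction goes on for all time, unless at some time every point of the universal cover is the centre of a neck or a cap in the sense of \cite[Definition~2.6]{BBM}. We fix such a flow, with sufficiently precise surgeries. It has the following properties.

\begin{enumerate}[(F1)]
\item The metrics are complete, the curvature is bounded on compact time intervals, and $S\ge-1$ for $t\ge1$.
\item At a singular time, $g_+$ differs from $g$ only on a locally finite union of disjoint closed $3$-balls. Each such ball $B$ contains, for $g$, half of a neck of positive scalar curvature whose radius is the cutoff parameter. Moreover $R(g_+)>0$ on $B$ and $\vol_{g_+}B\le\frac12\vol_gB$.
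\item For every $w>0$ there is $\bar r(w)>0$, and for every $r\le\bar r(w)$ there are $T,K,\tau>0$, such that the following holds. If $t\ge T$, and $B(x,t,r)$ has sectional curvature at least $-r^{-2}$ and volume at least $wr^3$, then $B(x,t,4r)\times[t-\tau,t]$ is unscathed and satisfies $|\Rm|\le K$.
\end{enumerate}

The bound on $S$ follows from the usual estimate $R\ge-3/(2t)$ for $\bar g$. Property (F2) holds because a ball containing a very long half-neck is replaced by an almost standard cap \cite[Theorem~5.2.2]{B3MP}. Property (F3) combines two estimates of Perelman. Corollary~6.8 of \cite{Per2} controls a parabolic neighbourhood of $(x,t)$ of radius $c(w)r$. Proposition~6.3(c) of \cite{Per2} and the Hamilton--Ivey pinching then bound the curvature on $B(x,t,5r)$, and Corollary~6.8 applies again, at a smaller scale, at each point of $B(x,t,4r)$. For flows with bubbling-off these estimates are \cite[Theorems~11.1.3 and~11.1.6]{B3MP}. They require neither compactness nor finite volume, see \cite[Section~3]{BBM}.

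At regular times, with $D_t$ the time derivative in an evolving orthonormal frame, we have
\begin{equation}\label{eq:evol}
D_tE=\Delta E+2\Rm(E),\qquad \partial_tS=\Delta S+2|E|^2-4S,
\end{equation}
and $\partial_t\,d\vol=-S\,d\vol$. In dimension $3$, the difference between $\Rm$ and the tensor of constant curvature $-1$ is a linear function of $E$. Hence $\Rm(E)=E-Sg+O(|E|^2)$. We write $|E|_1^2=|E|^2+|\nabla E|^2$.

\subsection{A renormalised energy}

In this subsection $(M,h)$ is any hyperbolic $3$-manifold. We fix compactly supported functions $\chi_i:M\to[0,1]$, equal to $1$ on an exhausting sequence of balls, with derivatives of each order bounded independently of $i$. Set
$$\Phi(s)=\tfrac12(1+e^{-s/2}),\qquad \omega(k)=\Div_hk-d\tr_hk.$$
For an admissible metric $g=h+k$ we define
$$\call(g)=\Phi(S)\frac{d\vol_g}{d\vol_h}-1+\frac14\Div_h\omega(k),\qquad \cale(g)=\int_M\call(g)\,d\vol_h .$$
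The linearisation of $S$ at $h$ is $\Div_h\omega(k)+2\tr_hk$, and $\Phi'(0)=-\frac14$. So $\call$ has no linear term, and $|\call(g)|\le C\sum_{j\le2}|\nabla_h^jk|^2$. Hence the integral converges, and $\cale(h+\chi_ik)\to\cale(g)$ by dominated convergence.

The next lemma is a combination of known results on Kleinian groups.

\begin{lem}\label{lem:approx}
For every compact domain $\Omega\subset M$ there are closed hyperbolic $3$-manifolds $(N_i,h_i)$ and embeddings $\phi_i:\Omega\to N_i$ such that $\phi_i^*h_i\to h$ smoothly.
\end{lem}

\begin{proof}
The class of geometric limits of closed hyperbolic $3$-manifolds is closed under geometric limits. By Thurston's Dehn filling theorem it contains the manifolds of finite volume.

By a theorem of R.~Brooks \cite{Bro}, a convex cocompact manifold has arbitrarily small quasiconformal deformations whose conformal boundary is packed by arbitrarily small circles, with triangular interstices. Remove the half-spaces bounded by these circles and by the dual circles. What remains has finite volume and contains a ball of prescribed radius about the base point, and its faces form two families which meet at right angles; see \cite[Sections~2 and~3]{FPS}. Doubling along one family, then along the other, gives a complete manifold of finite volume. So the class contains the convex cocompact manifolds.

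These approximate all geometrically finite manifolds of infinite volume \cite{FPS,Zev}. (An elementary group is first approximated by its Klein combinations with far away Schottky groups.) By the strong density theorem \cite[Corollary~12.3]{NS}, geometrically finite manifolds approximate all manifolds with finitely generated fundamental group. Finally, any Kleinian group is an increasing union, hence a geometric limit, of finitely generated subgroups.
\end{proof}

\begin{prop}\label{prop:positive}
Every admissible metric satisfies $\cale(g)\ge0$.
\end{prop}

\begin{proof}
Suppose first that $M$ is closed. By Perelman's theorem, every metric on $M$ with $R\ge-6$ has volume at least $\vol_hM$ \cite[Theorem~2.1]{AST}. In particular $M$ has no metric with $R\ge0$, so some conformal metric $u^4g$ has scalar curvature $-6$. Multiplying $-8\Delta u+Ru=-6u^5$ by $u$ gives $6\int u^6\le\int R_-u^2$. By H\"older's inequality,
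$$\vol_hM\le\int u^6\,d\vol_g\le\int(1-S/6)_+^{3/2}\,d\vol_g .$$
Since $(1-s/6)_+^{3/2}\le e^{-s/4}\le\Phi(s)$, we get $\cale(g)\ge0$.

In general we may assume that $k=g-h$ is supported in the interior of a compact domain $\Omega$. Then $\cale(g)$ is the limit of the energies of the metrics $h_i+(\phi_i)_*k$ on the closed manifolds $(N_i,h_i)$ of Lemma~\ref{lem:approx}.
\end{proof}

\begin{rem}
If $M$ is convex cocompact and $S\in L^1$, the volume-renormalised mass of \cite{DKM} equals $4\cale(g)+4\int(1-\Phi(S))\,d\vol_g$. It is therefore nonnegative when $R\ge-6$. For metrics asymptotic to $\Hh^3$ this was proved in \cite{BC,DKM,McC}. The proof of McCormick \cite{McC}, which adapts an argument of M.~Reiris, is also a reduction to volume comparison on closed manifolds.
\end{rem}

\begin{lem}\label{lem:mono}
Let $g(\cdot)$ be a smooth solution of \eqref{eq:flow} on $M\times[t_0,t_1]$ with bounded curvature. If $g(t_0)$ is admissible, then so is each $g(t)$, and
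$$\cale(g(t_1))+\frac12\int_{t_0}^{t_1}\!\!\int_Me^{-S/2}|E|^2\,d\vol\,dt\le\cale(g(t_0)).$$
\end{lem}

\begin{proof}
All derivatives of the curvature are bounded at time $t_0$, hence on $[t_0,t_1]$ by Shi's estimates. So $k(t)=g(t)-h$ has bounded $h$-derivatives of all orders. By \eqref{eq:evol}, the bounded function $u=\sum_{i\le j}|\nabla^iE|^2$ satisfies $\partial_tu\le\Delta u+Cu$. Integrate this against weights $\psi$ which equal $1$ on a large ball, decay like $e^{-3\,\mathrm{dist}}$ outside it, and satisfy $|\Delta\psi|\le C\psi$. Gronwall's lemma shows that $u$ stays bounded in $L^1$. Since $k(t)=k(t_0)-2\int_{t_0}^tE$, the metric $g(t)$ is admissible.

From \eqref{eq:evol} we compute
$$\partial_t\call=\Div_hX-\Big(\Phi''|\nabla S|^2-2\Phi'|E|^2+S(4\Phi'+\Phi)\Big)\frac{d\vol_g}{d\vol_h},$$
where $X=\frac{d\vol_g}{d\vol_h}\nabla^g\Phi(S)-\frac12\omega(E)^\sharp$. Here $\Phi''>0$, $-2\Phi'=\frac12e^{-S/2}$, and $S(4\Phi'+\Phi)=\frac12S(1-e^{-S/2})\ge0$. The Bianchi identity reads $\Div_gE-dS=-\frac12dS$, so the linear terms of $X$ cancel:
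$$|X|\le C(|k|+|\nabla_hk|+|E|)\,|E|_1 .$$
Thus $X\in L^1$. Multiply by $\chi_i$, integrate, and let $i\to\infty$.
\end{proof}

\subsection{Existence for all time}

We return to the flow of Section~\ref{sec:known}. Note that if $g$ is admissible, then $g-h$ and its derivatives tend to zero at infinity in $M_0$, because the injectivity radius is bounded below there. The set $M_0$ is noncompact and has compact boundary.

\begin{prop}\label{prop:exist}
The flow $g(\cdot)$ is defined on $[0,\infty)$, each $g(t)$ is admissible, and
\begin{equation}\label{eq:diss}
\int_0^\infty\!\!\int_Me^{-S/2}|E|^2\,d\vol\,dt\le2\cale(g_0)<\infty .
\end{equation}
\end{prop}

\begin{proof}
Suppose that $g(t)$ is admissible at a singular time $t$. The half-necks in (F2) have a definite volume and satisfy $S>6$. As $E\in L^2$, there are finitely many of them. So $g_+(t)-g(t)$ has compact support, and $g_+(t)$ is admissible. On each surgery ball,
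$$\int_B\Phi(S(g_+))\,d\vol_{g_+}\le\vol_{g_+}B\le\tfrac12\vol_gB\le\int_B\Phi(S(g))\,d\vol_g .$$
Hence $\cale(g_+(t))\le\cale(g(t))$. By induction on the singular times, Lemma~\ref{lem:mono} and Proposition~\ref{prop:positive} give admissibility and \eqref{eq:diss} for as long as the flow exists.

Suppose that the construction stops at time $T$. The universal cover of $(M,g(T))$ is bilipschitz to $\Hh^3$. Its balls grow exponentially in volume, so its necks have bounded size. Its caps then have bounded diameter, since a $3$-ball in $\Hh^3$ lies in the convex hull of its boundary. So every point of $M$ is within a bounded distance of a point where $R>0$. This is false far out in $M_0$.
\end{proof}

\section{Convergence of the thick part}

For $w>0$, the \emph{$w$-thick part} $M^+(w,t)$ is the closed set of points $x$ such that $B(x,t,1)$ has sectional curvature at least $-2$ and volume at least $w$. The following result is the analogue of \cite[7.1--7.2]{Per2}, with \eqref{eq:diss} in place of the monotonicity of the volume.

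\begin{prop}\label{prop:limit}
Let $t_n\to\infty$ and $x_n\in M^+(w,t_n)$. After passing to a subsequence, there are a pointed hyperbolic $3$-manifold $(H,g_H,x_\infty)$ and embeddings $f_n$ of an exhausting sequence of subsets of $H$ into $M$, with $f_n(x_\infty)=x_n$, such that the following holds. For every compact $\Omega\subset H$ and every $\tau>0$, the set $f_n(\Omega)\times[t_n-\tau,t_n]$ is unscathed for large $n$, and $f_n^*g(t_n+s)\to g_H$ smoothly on $\Omega$, uniformly for $s\in[-\tau,0]$.
\end{prop}

We call $H$ a \emph{hyperbolic limit}.

\begin{proof}
Say that a sequence $(x_n,t_n)$ is \emph{good} if $t_n\to\infty$ and the hypothesis of (F3) holds with fixed constants $w$ and $r\le\bar r(w)$. By Bishop--Gromov comparison, the given sequence is good.

\begin{claim}\label{claim:local}
For a good sequence, with $\tau$ given by (F3), $E$ and all its derivatives tend to zero uniformly on $B(x_n,t_n,3r)\times[t_n-\tau/2,t_n]$.
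\end{claim}

Indeed, on this set all derivatives of the curvature are bounded by Shi's estimates, and small balls have a definite volume. A point where $|E|\ge c>0$ would make a definite contribution to the integral of $e^{-S/2}|E|^2$ over $M\times[t_n-\tau,t_n]$, which tends to zero by \eqref{eq:diss}. The derivatives are handled by interpolation.

\begin{claim}\label{claim:global}
For a good sequence and every $A>0$, $E$ tends to zero uniformly on $B(x_n,t_n,A)$.
\end{claim}

Let $\rho>0$ be the supremum of the radii $A$ for which this holds, and suppose that $\rho<\infty$. If $A<\rho$, every sequence of points of $B(x_n,t_n,A)$ is good. So each subsequence has a further subsequence along which the balls $B(x_n,t_n,\rho)$ converge smoothly to a possibly incomplete manifold $(X,x_\infty)$ of curvature $-1$. The exponential map gives a local isometry $p$ from a ball $B=B(o,\rho)\subset\Hh^3$ onto $X$. It is injective on a ball of definite radius about $o$.

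We bound the multiplicity of $p$. If $y_1,\dots,y_m$ are distinct points with the same image, there are isometries $\gamma_i$ of $\Hh^3$ with $\gamma_iy_i=y_1$ and $p\circ\gamma_i=p$ near $y_i$. They move $o$ by at most $2\rho$. For $i\ne j$ and $\gamma=\gamma_i^{-1}\gamma_j$ we have $p\circ\gamma=p$ near $y_j$, hence on the convex set $B\cap\gamma^{-1}B$. As $p$ is injective near $o$, the isometry $\gamma$ lies outside a definite neighbourhood of the identity. So $m\le m_0$, where $m_0$ does not depend on the subsequence.

It follows that a ball $B(y,r')\subset X$ with $d(x_\infty,y)\le\rho-2r'$ has volume at least $4r'^3/m_0$. Fix $r'<\min\{\bar r(1/m_0),\rho/4,1/2\}$. Claim~\ref{claim:local} applies with the constants $1/m_0$ and $r'$ at all points of $B(x_n,t_n,\rho-2r')$. So $E\to0$ on $B(x_n,t_n,\rho+r')$. Since $r'$ does not depend on the subsequence, this contradicts the definition of $\rho$ and proves Claim~\ref{claim:global}.

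The two claims give a complete hyperbolic limit $(H,x_\infty)$ for $s=0$. By Claim~\ref{claim:local} there is $\tau_0>0$, depending only on $(H,x_\infty)$, such that $(x_n,t_n+s_n)$ is good for every sequence $s_n\in[-\tau_0,0]$. Fix $A$. By Claim~\ref{claim:global}, $E\to0$ on $B(x_n,t_n+s,2A+1)$ uniformly for $s\in[-\tau_0,0]$. So (F3) and Claim~\ref{claim:local} apply with uniform constants at all points of the balls $B(x_n,t_n+s,2A)$. Going back from $t_n$ in finitely many steps of definite length, we find that $B(x_n,t_n,A)\times[t_n-\tau_0,t_n]$ is unscathed, and that the metric on it changes by $o(1)$ in every $C^j$-norm. At the times $t_n-\tau_0$ the limit is again $(H,x_\infty)$, so we can repeat the argument with the same $\tau_0$.
\end{proof}

\begin{corol}\label{cor:L2}
For every $w>0$, $\int_{M^+(w,t)}|E|_1^2\,d\vol\to0$ as $t\to\infty$.
\end{corol}

\begin{proof}
For large $t$ and $x\in M^+(w,t)$, the flow is smooth and has uniformly bounded geometry on $B(x,t,2)\times[t-1,t]$. Interior estimates for the linear equation \eqref{eq:evol} give
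$$|E|_1^2(x,t)\le C(w)\int_{t-1}^t\int_{B(x,t,1)}e^{-S/2}|E|^2 .$$
Integrate over $x$, and use Fubini's theorem and \eqref{eq:diss}.
\end{proof}

\section{Incompressibility of the hyperbolic limits}

This section is devoted to the following statement.

\begin{prop}\label{prop:incomp}
Let $H$ and $f_n$ be as in Proposition~\ref{prop:limit}. If $c$ is a noncontractible loop in $H$, then $f_n(c)$ is noncontractible in $M$ for all large $n$.
\end{prop}

Hamilton's argument \cite{Ham} follows one hyperbolic piece for an unbounded time. We can only follow it for a bounded time, so we need an a priori bound on the area of compressing disks.

\subsection{A uniform isoperimetric inequality}

For a contractible loop $c$ in $M$, let $A_t(c)$ be the infimum of the $g(t)$-areas of the disks which it bounds. We use the form of Hamilton's estimate given in \cite{Per3}.

\begin{lem}\label{lem:area}
Let $c$ be a smooth embedded contractible loop whose total curvature is at most $\kappa$ for all the metrics $g(s)$, $s\in[t-\tau,t]\subset[1,\infty)$. Then
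$$A_t(c)\le e^{-\tau/2}A_{t-\tau}(c)+2(1-e^{-\tau/2})(\kappa-2\pi).$$
\end{lem}

\begin{proof}
The function $s\mapsto A_s(c)$ is continuous except for downward jumps at singular times. Let $s$ be a regular time. The universal cover has bounded geometry, so a lift of $c$ bounds a least area disk $D$ \cite{Mor}. It is a branched minimal immersion, smooth up to the boundary \cite{HH}. Under \eqref{eq:flow} the area of $D$ has derivative
$$-\int_D\tr_{TD}E=-\int_D\big(1+S/2+\sec(TD)\big).$$
The Gauss equation and the Gauss--Bonnet formula give $\int_D\sec(TD)\ge2\pi-\kappa$; branch points only improve this inequality. Since $S\ge-1$, the upper right derivative of $A_s(c)$ is at most $-\frac12A_s(c)+\kappa-2\pi$. The lemma follows by integration.
\end{proof}

Fix $\mu_3\in(0,1)$ smaller than the Margulis constant. In any hyperbolic $3$-manifold $H$, the set $\{\inj\ge\mu_3/2\}$ is nonempty. The set $H_*=\{\inj\ge\mu_3/4\}$ has path connected preimage in $\Hh^3$, namely the complement of disjoint tubes and horoballs. Choose a universal $w_0>0$ such that unit balls centred in $H_*$ have volume at least $2w_0$. Define
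$$I(t)=\sup\frac{A_t(c)}{1+\length_t(c)},$$
where $c$ runs over the loops in $M^+(w_0,t)$ which are contractible in $M$.

\begin{lem}\label{lem:iso}
The function $I$ is bounded on $[0,\infty)$.
\end{lem}

\begin{proof}
On a compact time interval the metrics $g(t)$ are uniformly bilipschitz to $h$. So $I$ is bounded there, by the linear isoperimetric inequality of $\Hh^3$. Below, the constants $C$, $C_1$, $C_2$ do not depend on $t$, $\tau$ or $c$.

Call \emph{anchor} a point of $M^+(w_0,t)$ where the injectivity radius is at least $\mu_3/4$. There are $C_1$ and $C_2$ such that, for large $t$:
\begin{enumerate}[(a)]
\item every point of $M^+(w_0/2,t)$ is within distance $C_1$ of an anchor;
\item every path of length at most $2C_1+1$ between two anchors is homotopic, with fixed endpoints and by a homotopy of area at most $C_2$, to a path in $M^+(w_0,t)$ of length at most $C_2$.
\end{enumerate}
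Indeed, a sequence of counterexamples would give a hyperbolic limit contradicting one of the two properties of $H$ just recalled. Now cut a contractible loop $c\subset M^+(w_0/2,t)$ into arcs of length at most $1$, and apply (a) and (b). This gives
\begin{equation}\label{eq:push}
A_t(c)\le C(I(t)+1)(1+\length_t(c)).
\end{equation}

Let $c\subset M^+(w_0,t)$ be contractible, and set $\ell=1+\length_t(c)$. For large $t$ the $1$-neighbourhood of $c$ has uniformly bounded geometry. Inscribe a geodesic polygon in $c$, round its corners and perturb it. We obtain a smooth embedded loop $\hat c$, whose length and total curvature are at most $C\ell$, and a homotopy from $c$ to $\hat c$ of area at most $C\ell$ in this neighbourhood.

Fix $\tau>0$. By Proposition~\ref{prop:limit}, for $t\ge T(\tau)$ these bounds hold, with $2C$ in place of $C$, at all times in $[t-\tau,t]$, and moreover $c\subset M^+(w_0/2,t-\tau)$. Lemma~\ref{lem:area} for $\hat c$, followed by \eqref{eq:push} at time $t-\tau$, yields
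$$A_t(c)\le e^{-\tau/2}A_{t-\tau}(c)+C\ell\le\big(Ce^{-\tau/2}I(t-\tau)+C\big)\ell .$$
Choose $\tau$ so that $Ce^{-\tau/2}\le\frac12$. Then $I(t)\le\frac12I(t-\tau)+C$ for all $t\ge T(\tau)$, and $I$ is bounded.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:incomp}}

Suppose that $f_n(c)$ is contractible for infinitely many $n$. In $H$, the loop $c$ is freely homotopic to a closed geodesic or to arbitrarily short closed horocycles. After a perturbation, it is homotopic to a smooth embedded loop $c_1$ of total curvature less than $1$. It is also homotopic to a loop $c_2$ in $H_*$. Fix a homotopy between $c_1$ and $c_2$.

Let $\tau>0$. For large $n$, the loop $f_n(c_2)$ lies in $M^+(w_0,t_n-\tau)$. By Lemma~\ref{lem:iso} we have $A_{t_n-\tau}(f_n(c_1))\le A_0$ for large $n$, where $A_0$ does not depend on $\tau$. The total curvature of $f_n(c_1)$ is at most $\pi$ throughout $[t_n-\tau,t_n]$. Lemma~\ref{lem:area} gives
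$$0\le A_{t_n}(f_n(c_1))\le e^{-\tau/2}A_0-2\pi(1-e^{-\tau/2}),$$
which is false if $\tau$ is large.\qed

\section{A rigidity theorem}

In this section $(M,h)$ is any hyperbolic $3$-manifold, and all constants are universal. A metric $g$ is \emph{$\epsi$-pinched} if $|\nabla^jE|\le\epsi$ for $j=0,1,2$. We set
$$\cald(g)=\int_M|E|_1^2\,d\vol_g .$$

Let $g$ be admissible and $\epsi$-pinched, with $\epsi$ small. The lifts of $g$ and $h$ to $\Hh^3$ are bilipschitz and negatively curved, so they have the same sphere at infinity. For $\xi$ in this sphere, let $V=V_\xi$ be the $g$-unit vector field pointing to $\xi$. Then $-\nabla V$ is the Hessian of a Busemann function, and we write
$$-\nabla V=\Id-V\otimes V+Y .$$
The tensor $Y=Y_\xi$ is symmetric, $YV=0$, and $|Y|\le C\epsi$ by Hessian comparison.

Let $\theta=\theta(x,\xi)$ be the $h$-unit vector at $x$ pointing to $\xi$, and let $\nu_x$ be the visual probability measure of $h$ at $x$. The \emph{natural map} \cite{BCG} sends $x$ to the unique point $F(x)$ such that
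\begin{equation}\label{eq:bary}
\int V_\xi(F(x))\,d\nu_x(\xi)=0 .
\end{equation}
It is equivariant and of class $C^1$. If $y$ is far from $x$, then $V_\xi(y)$ almost points to $x$ for all $\xi$ outside a set of small $\nu_x$-measure. So $d(x,F(x))$ is bounded in terms of the bilipschitz constant. Hence $F$ descends to a map $(M,h)\to(M,g)$ which is properly homotopic to the identity, and has degree one. Let $J$ be its Jacobian. Writing $v=V_\xi(F(x))$, we define the \emph{defect}
$$\delta(x)=\min_O\int|v-O\theta|^2\,d\nu_x\in[0,4],$$
where $O$ runs over the orientation preserving isometries $(T_xM,h)\to(T_{F(x)}M,g)$.

\begin{theo}\label{thm:rigid}
There are universal constants $\epsi_1,C>0$ such that, if $g$ is admissible and $\epsi_1$-pinched and $g-h$ tends to zero at infinity in $C^4$-norm, then
$$\int_M\delta\,d\vol_h\le C\,\cald(g).$$
\end{theo}

\subsection{Pointwise estimates}

Set $W(x)=\int Y_\xi(F(x))\,d\nu_x(\xi)$, so that $|W|\le C\epsi$.

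\begin{lem}\label{lem:point}
There is $\delta_0>0$ such that the following holds for small $\epsi$.
\begin{enumerate}[(i)]
\item Everywhere, $|J|\le2$ and $J\le1-\delta/18+C\epsi$.
\item Where $\delta\le\delta_0$, for a minimising isometry $O$ we have
\begin{gather*}
|dF-O|\le C(\sqrt\delta+|W|)\le\tfrac1{10},\\
J\le1-\delta/18-\tfrac32\tr W+C|W|(\sqrt\delta+|W|).
\end{gather*}
\item The function $\min\{\delta,\delta_0\}$ is $C$-Lipschitz.
\end{enumerate}
\end{lem}

\begin{proof}
Let $G=\int v\otimes v\,d\nu_x$ and $L=3\int v\otimes\theta\,d\nu_x$. The logarithmic gradient of the density of $\nu_x$ is $2\theta$, so differentiating \eqref{eq:bary} gives
\begin{equation}\label{eq:dF}
(\Id-G+W)\,dF=\tfrac23L .
\end{equation}
Set $p=\det L$, $q=\det(3G)^{1/2}$ and $J_0=\frac8{27}\,p/\det(\Id-G)$. Bessel's inequality gives $LL^*\le3G$. Also $G>0$ and $\tr G=1$. Hence $|p|\le q\le1$. The elementary symmetric functions of $G$ satisfy $\sigma_3=q^2/27$ and $\sigma_2\ge\sqrt{3\sigma_3}=q/3$. Therefore
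$$\det(\Id-G)=\sigma_2-\sigma_3\ge\frac{q(9-q)}{27},\qquad |J_0|\le\frac{8|p|}{q(9-q)}\le\frac8{9-|p|}\le1 .$$
We have $\delta=2-\frac23\max_O\tr(O^*L)$. If $p>0$, this maximum is the sum of the singular values of $L$, which is at least $3p^{1/3}\ge3p$. Then $1-J_0\ge(1-p)/9\ge\delta/18$. If $p\le0$, then $J_0\le0$. In both cases $J_0\le1-\delta/18$.

Since $\pm Y\le C\epsi(\Id-V\otimes V)$, we have $\pm W\le C\epsi(\Id-G)$. So
$$J=\frac{J_0}{\det(\Id+(\Id-G)^{-1}W)}=J_0\,(1+O(\epsi)),$$
which proves (i). By definition of $\delta$ we have $|G-\frac13\Id|+|L-O|\le C\sqrt\delta$. Inserting this into \eqref{eq:dF} and into the last formula proves (ii). Finally, the covariant derivative of $L$ is bounded by $C(1+|dF|)$, so (ii) implies (iii).
\end{proof}

By (iii) there is $\rho_0>0$ such that $\delta\le\delta_0$ on $B(x,\rho_0)$ whenever $\delta(x)\le\delta_0/2$. Let $\sys_g(y)\in(0,\infty]$ denote the length of a shortest noncontractible loop based at $y$. We record two consequences of Theorem~\ref{thm:rigid}.

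\begin{corol}\label{cor:rigid}
Let $g$ be as in Theorem~\ref{thm:rigid}.
\begin{enumerate}[(i)]
\item If $\mu\le\rho_0/3$, then $\vol_g\{\sys_g\le\mu\}\le2\,\vol_h\{\sys_h\le2\mu\}+C\,\cald(g)$.
\item If $g$ is hyperbolic, then $F$ is an isometry.
\end{enumerate}
\end{corol}

\begin{proof}
The set $F(\{\delta>\delta_0/2\})$ has volume at most $C\cald(g)$. Let $y$ be outside it. All preimages of $y$ have positive Jacobian, so there is exactly one, say $x$. On $B(x,\rho_0)$ the map $F$ is a local diffeomorphism which distorts lengths by a factor less than $2$. Hence a noncontractible loop at $y$ of length at most $\mu$ lifts to a path of length at most $2\mu$ starting at $x$. This path ends at $x$ and is noncontractible, so $\sys_h(x)\le2\mu$. Since $|J|\le2$, this proves (i). If $g$ is hyperbolic, then $\delta$ and $W$ vanish, and $F$ is a local isometry of degree one.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:rigid}}

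We first assume that $M$ is closed. The plan is to integrate the upper bound for $J$ and compare it with the lower bound for the volume in Proposition~\ref{prop:positive}. The terms which are linear in $E$ will cancel.

Let $\chi=\min\{1,(2-2\delta/\delta_0)_+\}$. This function vanishes where $\delta\ge\delta_0$, and $1-\chi+|d\chi|\le C\delta$ almost everywhere. For a $\pi_1M$-invariant function $f(y,\xi)$ we set
$$[f]=\int_M\chi(x)\int f(F(x),\xi)\,d\nu_x(\xi)\,d\vol_h(x).$$
We also write
$$\mathbf d=\int_M\delta\,d\vol_h,\qquad \mathbf a=\cald(g)+\epsi^2\mathbf d,\qquad \mathbf r=\mathbf a+\sqrt{\mathbf a\,\mathbf d}.$$
Note that $\epsi\mathbf d\le\mathbf r$. By Lemma~\ref{lem:point} we have $\chi\le2J+C\delta$. As $F$ has degree one, it follows that
\begin{equation}\label{eq:pull}
[\,|E|_1^2\,]\le C\mathbf a .
\end{equation}

The geodesic flow of $h$ moves $x$ in the direction $\theta$, fixes $\xi$, and preserves the measure $d\nu_x\,d\vol_h$. So the derivative of $\chi(x)f(F(x),\xi)$ along this flow has integral zero. By Lemma~\ref{lem:point}(ii), $\int|v-dF(\theta)|^2d\nu_x\le C(\delta+|W|^2)$ on the support of $\chi$. Writing $Vf$ for the derivative of $f(\cdot,\xi)$ along $V_\xi$, we deduce that
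\begin{equation}\label{eq:ibp}
\big|[Vf]\big|\le C\,[\,|\nabla f|^2]^{1/2}\big(\mathbf d+[\,|Y|^2]\big)^{1/2}+C\sup|f|\;\mathbf d .
\end{equation}

\begin{claim}\label{claim:Y}
$|Y|+|\nabla Y|+|\nabla^2Y|\le C\epsi$ and $[\,|Y|^2+|\nabla Y|^2]\le C\mathbf a$.
\end{claim}

\begin{proof}
By the stable manifold theorem, $Y_\xi(y)$ is smooth in $y$, and its derivatives are continuous in $(y,\xi)$. The Riccati equation for the horospheres reads
\begin{equation}\label{eq:riccati}
\nabla_VY=2Y+Y^2+\mathcal R,\qquad \mathcal R=R(\cdot,V)V+\Id-V\otimes V .
\end{equation}
The tensor $\mathcal R$ is a contraction of $E\otimes V\otimes V$, and $\tr\mathcal R=E(V,V)$. For any tensor $T$ we have
$$(\nabla_V\nabla T)(X)=\nabla_X(\nabla_VT)+\nabla_{-\nabla_XV}T+\Rm*T .$$
Since $-\nabla V\ge0$, the middle term has nonnegative inner product with $\nabla T$. Differentiating \eqref{eq:riccati}, we obtain successively for $j=0,1,2$
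\begin{equation}\label{eq:bochner}
V|\nabla^jY|^2\ge|\nabla^jY|^2-C\sum_{i<j}|\nabla^iY|^2-C\sum_{i\le j}|\nabla^iE|^2,
\end{equation}
and $|\nabla^jY|\le C\epsi$. The latter follows by evaluating \eqref{eq:bochner} at a maximum of $|\nabla^jY|$ on the compact space of pairs $(y,\xi)$ modulo $\pi_1M$.

For a large constant $\Lambda$, the function $\Psi=\Lambda|Y|^2+|\nabla Y|^2$ therefore satisfies
$$\Psi\le2V\Psi+C|E|_1^2,\qquad |\nabla\Psi|^2\le C\epsi^2\Psi,\qquad \Psi\le C\epsi^2 .$$
By \eqref{eq:pull} and \eqref{eq:ibp}, $[\Psi]\le C\epsi[\Psi]^{1/2}(\mathbf d+[\Psi])^{1/2}+C\mathbf a$. For small $\epsi$ this gives $[\Psi]\le C\mathbf a$.
\end{proof}

\begin{claim}\label{claim:trace}
$[\tr Y]=-\frac16\int_MS\,d\vol_g+O(\mathbf r)$.
\end{claim}

\begin{proof}
The trace of \eqref{eq:riccati} is $2\tr Y=V\tr Y-|Y|^2-E(V,V)$. By \eqref{eq:ibp} and Claim~\ref{claim:Y}, the first two terms on the right contribute $O(\mathbf r)$. Since $|G-\frac13\Id|\le C\sqrt\delta$, the bound \eqref{eq:pull} gives $[E(V,V)]=\frac13[S]+O(\mathbf r)$. Finally $|\chi-J|\le C\chi(\sqrt\delta+|W|)+C\delta$, so
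$$[S]=\int_M(S\circ F)\,J\,d\vol_h+O(\mathbf r)=\int_MS\,d\vol_g+O(\mathbf r).\qedhere$$
\end{proof}

Write $J=\chi J+(1-\chi)J$, and estimate the two terms by Lemma~\ref{lem:point}(ii) and (i) respectively. The two claims give
\begin{align*}
\vol_gM=\int_MJ\,d\vol_h&\le\vol_hM-\frac{\mathbf d}{18}-\frac32[\tr Y]+C\mathbf r\\
&\le\vol_hM-\frac{\mathbf d}{18}+\frac14\int_MS\,d\vol_g+C\mathbf r .
\end{align*}
On the other hand $\Phi(S)\le1-S/4+CS^2$, so Proposition~\ref{prop:positive} gives
$$\vol_hM\le\vol_gM-\frac14\int_MS\,d\vol_g+C\cald(g).$$
Adding these inequalities, we get $\mathbf d\le C\mathbf r\le C\big(\cald(g)+\sqrt{\cald(g)\,\mathbf d}+\epsi\mathbf d\big)$. Hence $\mathbf d\le C\cald(g)$ if $\epsi\le2\epsi_1$, for a suitable $\epsi_1$. This proves the theorem for closed manifolds.

Now let $M$ be noncompact, and write $g=h+k$. By Lemma~\ref{lem:approx} we can transplant $\chi_ik$ to a closed hyperbolic manifold $(N_i,h_i)$, using an embedding $\phi_i$ which is as close to an isometry as we wish. Since $k\to0$ in $C^4$-norm, we can arrange that $g_i=h_i+(\phi_i)_*(\chi_ik)$ is $2\epsi_1$-pinched for large $i$, and that $\cald(g_i)\to\cald(g)$.

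Lift these metrics to $\Hh^3$, in such a way that the lifts of the $\phi_i$ tend to the identity. The lifted metrics $g_i$ are uniformly bilipschitz to $h$ and converge locally smoothly to $g$. By stability of quasigeodesics, their fields $V_\xi$ converge locally uniformly to those of $g$. Their natural maps stay at uniformly bounded distance from the identity, so they converge pointwise to $F$, by uniqueness in \eqref{eq:bary}. Hence the defects converge pointwise. The theorem follows from the closed case and Fatou's lemma.\qed

\section{Proof of the main theorem}

We return to the flow $g(\cdot)$ of Proposition~\ref{prop:exist}. Here is an outline of the argument. At a large time, the very thin regions of $M$ are cut off by almost horospherical tori. By Proposition~\ref{prop:incomp}, each of these tori bounds either a cusp of $M$ or a solid torus with a very long meridian. We can thus replace these regions by standard models and obtain an $\epsi$-pinched metric $g'$. We have no a priori bound on the number or the size of the tori. However, the replacement contributes to $\cald(g')$ at most $2\epsi^2$ times the volume of the thin part, and Corollary~\ref{cor:rigid} bounds this volume in terms of $\cald(g')$. So $\cald(g')$ is small, and the natural map is almost an isometry.

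\subsection{Replacing the thin part}

\begin{prop}\label{prop:fill}
Let $\epsi>0$, and let $\mu\in(0,\mu_3)$ be such that $\sys_h>2\mu$ on $M_0$. There are $w,T>0$ with the following property. For $t\ge T$ there exist a closed set $Z\subset M$ and an admissible $\epsi$-pinched metric $g'$ such that
\begin{enumerate}[(i)]
\item $g'-h$ and its derivatives tend to zero at infinity;
\item $M\setminus Z\subset M^+(w,t)$, and $g'=g(t)$ on $M\setminus Z$;
\item $\sys_{g'}\le\mu$ on $Z$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose a smooth function $\zeta$ on $[0,\infty)$ with $\zeta(0)>2$, $\zeta'<0$ on $[0,\mu/2)$ and $\zeta=0$ on $[\mu/2,\infty)$. Let
$$\beta(x)=\sum_c\zeta(\length(c)),$$
where $c$ runs over the nonconstant geodesic loops based at $x$. On a hyperbolic $3$-manifold, $\beta$ is smooth and supported in the Margulis tubes and cusps. Where it is positive, it is a function of the depth in the tube or cusp, with positive derivative except on the core of a tube. If $\beta(x)\le2$, the unit ball at $x$ has volume at least $2w_1$, for some $w_1=w_1(\zeta)>0$.

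Let $t$ be large. By Proposition~\ref{prop:limit}, the function $\beta$ of $g(t)$ is smooth on the $1$-neighbourhood of $M^+(w_1,t)$, and the points of this neighbourhood where $\beta\le3/2$ lie in $M^+(w_1,t)$. Pick a regular value $a\in(1/2,1)$. Then
$$P=\{x\in M^+(w_1,t)\mid\beta(x)\le a\}$$
is a closed domain with smooth boundary, and $\beta=a$ on $\partial P$. Since $g(t)$ is admissible, $P$ coincides with $M_0$ outside a compact set. So $\partial P$ is compact, and $P$ has a noncompact component $P_1$. For a component $\Sigma$ of $\partial P_1$, let $Q$ be the closure of the component of $M\setminus P_1$ adjacent to $\Sigma$.

\begin{claim}\label{claim:tori}
For every $\eta\in(0,1)$ there are $w\in(0,w_1]$ and $T$ such that, for $t\ge T$, each $\Sigma$ satisfies one of the following.
\begin{enumerate}[(a)]
\item $Q\subset M^+(w,t)$.
\item $\Sigma$ is a torus. It has a flat metric $\sigma$ and a collar $\Sigma\times[0,1]\subset Q$ on which $g(t)$ is $\eta$-close in $C^4$-norm to $ds^2+e^{-2s}\sigma$. Some closed $\sigma$-geodesic has length at most $2\mu/3$, and no closed $\sigma$-geodesic of length at most $1/\eta$ is contractible in $M$.
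\end{enumerate}
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:tori}]
Otherwise there are $t_n\to\infty$ and surfaces $\Sigma_n$ for which (b) fails, and (a) fails with $w=1/n$. We may assume that the regular values converge. Consider the hyperbolic limits $(H,x_\infty)$ along subsequences with base points $x_n\in\Sigma_n$. The functions $\beta$ converge smoothly, and $\beta(x_\infty)\ge1/2$.

\paragraph{Case 1} For one of these limits, $x_\infty$ lies in a tube.

The component $\Omega$ of $\{\beta\ge1/4\}$ containing $x_\infty$ is a compact solid torus. For large $n$, the torus $f_n(\partial\Omega)$ lies in $P$. As $P_1$ is connected, noncompact and meets $f_n(\Omega)$, it contains this torus. Hence $Q_n\subset f_n(\Omega)$, and (a) holds with a fixed $w$. This is a contradiction.

\paragraph{Case 2} For all these limits, $x_\infty$ lies in a cusp.

Then every pointed limit of the surfaces $\Sigma_n$ is a horospherical cross-section of a cusp, that is, a flat torus or a flat cylinder. If the diameters of the $\Sigma_n$ are bounded along a subsequence, we may assume that they converge to a flat torus. Otherwise every limit is a cylinder, and its circumference is determined by the limit of the regular values. In that case, cover $\Sigma_n$ by a cyclic chain of almost isometric charts modelled on a fixed segment of this cylinder. Since $\Sigma_n$ is orientable, we may take each transition map close to a translation. We make it a translation by a small correction near the overlap. These corrections are independent of one another, so their size does not depend on the length of the chain.

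In both cases $\Sigma_n$ is a torus, with a flat metric $\sigma_n$ which differs from the induced metric by $o(1)$ in every $C^j$-norm. The normal exponential map gives the collar in (b) for large $n$, since it gives an exact cusp collar in every limit. Each limit cross-section contains a closed horocycle of length less than $2\sinh(\mu/4)$, which provides the short $\sigma_n$-geodesic. Finally, a sequence of closed $\sigma_n$-geodesics of length at most $1/\eta$ subconverges to a closed horocycle in some limit $H$. This horocycle is noncontractible in $H$. By Proposition~\ref{prop:incomp}, the geodesics in the subsequence are eventually noncontractible in $M$. So (b) holds for large $n$, which is a contradiction.
\end{proof}

We modify the metric on each $Q$ of type (b). The torus $\Sigma$ contains a loop which is noncontractible in $M$, so it does not lie in a $3$-ball. If it is compressible, it therefore bounds a solid torus, because $M$ is irreducible. If it is incompressible, its fundamental group is parabolic, so it is parallel to a cross-section of a cusp of $M$ \cite{Wal}. The solid torus, or the product neighbourhood of the cusp, meets $P$ in a compact set. So it lies on the side of $\Sigma$ opposite to $P_1$, and equals $Q$.

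Suppose that $Q$ is a solid torus. Its meridian has $\sigma$-length $m>1/\eta$. There is a hyperbolic tube of radius $r$, where $2\pi\sinh r=m$, whose boundary is isometric to $(\Sigma,\sigma)$ by a map preserving meridians. On the unit collar of the boundary, the metric of this tube differs from $ds^2+e^{-2s}\sigma$ by $O(m^{-2})$ in $C^4$-norm. Identify $Q$ with the tube, extending the identification of the collars, and interpolate from $g(t)$ to the tube metric across the collar.

Suppose that $Q$ is a product neighbourhood of a cusp. Extend the collar coordinates to $Q=\Sigma\times[0,\infty)$, in such a way that $h=ds^2+e^{-2s}\sigma_h$ for large $s$, with $\sigma_h$ flat and defining the same affine structure as $\sigma$. Take the model $ds^2+e^{-2s}\sigma_s$, where $\sigma_s$ is a path of such flat metrics which equals $\sigma$ for $s\le1$, equals $\sigma_h$ for large $s$, and moves very slowly. Interpolate across the collar as before.

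Let $g'$ be the resulting metric, and let $Z$ be the union of the finitely many $Q$ of type (b). If $\eta$ is small, $g'$ is $\epsi$-pinched on $Z$. Property (ii) holds by construction, and by Proposition~\ref{prop:limit} it implies that $g'$ is $\epsi$-pinched off $Z$ for large $t$. The far part of each cusp of $M$ lies in some $Q$ of type (b), so $g'=h$ there. This gives admissibility and (i). The parallel copies of the short geodesic of $\Sigma$ sweep out $Q$, have $g'$-length at most $\mu$, and are noncontractible in $M$. This gives (iii).
\end{proof}

\subsection{Convergence away from the cusps}

Apply Proposition~\ref{prop:fill} with $\mu\le\rho_0/3$ and $\epsi\le\epsi_1$. Let $v_0$ be the finite volume of $M\setminus M_0$, a set which contains $\{\sys_h\le2\mu\}$. By Corollaries~\ref{cor:L2} and~\ref{cor:rigid}, as $t\to\infty$,
$$\cald(g')\le\int_{M^+(w,t)}|E|_1^2\,d\vol+2\epsi^2\,\vol_{g'}Z\le o(1)+2\epsi^2\big(2v_0+C\cald(g')\big).$$
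The constant $C$ is universal, and $\cald(g')$ is finite. So for small $\epsi$ we get $\cald(g')\le8v_0\epsi^2+o(1)$. Now let $\epsi=\epsi(t)$ and $\mu=\mu(t)$ tend to zero slowly enough. We obtain metrics $g'_t$ and sets $Z_t$ with $\cald(g'_t)\to0$. Let $F_t:(M,h)\to(M,g'_t)$ be the natural map, $J_t$ its Jacobian and $\delta_t$ its defect. By Theorem~\ref{thm:rigid}, $\int\delta_t\to0$.

Fix $\iota>0$ and set $M_\iota=\{\inj_h>\iota\}$. The $1$-neighbourhood of $M_\iota$ lies in $M_{\iota'}$ for some $\iota'>0$. By Lemma~\ref{lem:point}(iii), $\delta_t\to0$ uniformly on $M_{\iota'}$. By Lemma~\ref{lem:point}(ii), $F_t$ is a local diffeomorphism there for large $t$, and $F_t^*g'_t\to h$ uniformly.

\begin{claim}\label{claim:inj}
For large $t$, $F_t$ is injective on $M_\iota$, and $F_t(M_\iota)\cap Z_t=\emptyset$.
\end{claim}

\begin{proof}
Let $n(y)$ be the number of preimages of $y$. Since $F_t$ has degree one, the area formula gives
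$$\int_M(n-1)\,d\vol_{g'_t}=2\int_M(J_t)_-\,d\vol_h\le C\int_M\delta_t\,d\vol_h\to0 .$$
Suppose that $F_t(x)=F_t(x')$ for distinct points $x,x'\in M_\iota$. The image of a segment of length at most $1/4$ issuing from $x$ has a second lift, issuing from $x'$, and the two lifts have distinct endpoints. So $n\ge2$ on $F_t(B(x,1/4))$, and
$$\int_{B(x,1/4)}J_t\le\int_{\{n\ge2\}}n\le2\int_M(n-1).$$
The left-hand side is bounded below in terms of $\iota$, so this is impossible for large $t$. The same argument gives injectivity on $M_{\iota'}$.

If $x\in M_\iota$ and $F_t(x)\in Z_t$, there is a noncontractible loop of length at most $\mu(t)$ at $F_t(x)$. It lifts to a path of length at most $2\mu(t)$ starting at $x$, which is closed by injectivity. This is impossible once $\mu(t)<\iota$.
\end{proof}

Hence $F_t^*g(t)=F_t^*g'_t\to h$ uniformly on $M_\iota$. Let $p\in M$. Every ball about $p$ lies in some $M_\iota$, so for large $t$ it is mapped almost isometrically onto a region where $g(t)$ is $\epsi(t)$-pinched. In particular $F_t(p)\in M^+(w,t)$ for a fixed $w>0$. By Proposition~\ref{prop:limit}, every sequence $(M,g(t_n),F_{t_n}(p))$ with $t_n\to\infty$ has a smoothly convergent subsequence, and the limit must be isometric to $(M,h,p)$. This proves Theorem~\ref{thm:main}(i).

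\subsection{The case without cusps}

In this case $M=M_\iota$ for some $\iota$. For large $t$ the map $F_t$ is a diffeomorphism, $Z_t$ is empty, and $M=M^+(w,t)$ for a fixed $w$. By Proposition~\ref{prop:limit}, $M\times[t-1,t]$ is unscathed for all large $t$, so there are finitely many singular times. Moreover the geometry is uniformly bounded, and $\sup|E|\to0$.

Let $E^\circ$ be the traceless part of $E$. We use N.~Koiso's Bochner formula \cite{Koi}. Integrating by parts in $\int\frac12|\nabla_iE^\circ_{jk}-\nabla_jE^\circ_{ik}|^2+|\Div E^\circ|^2\ge0$ gives
$$\int|\nabla E^\circ|^2\ge3\int|E^\circ|^2-C\int|E|^3 .$$
By \eqref{eq:evol}, the function $y(t)=\int|E|^2\,d\vol$ therefore satisfies
$$y'\le-2\int|\nabla E|^2+4\int\Big(|E^\circ|^2-\frac23S^2\Big)+C\int|E|^3\le(-2+C\sup|E|)\,y .$$
So $y$ decays exponentially. Interior estimates give
$$\|\nabla^jE(t)\|_{L^2\cap L^\infty}\le C_j\sup_{[t-1,t]}\sqrt y .$$
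In particular $\sup|E|$ is integrable in time. Hence $y\le Ce^{-2t}$, and $\|\nabla^jE(t)\|_{L^2\cap L^\infty}\le C_je^{-t}$ for all $j$. Integrating \eqref{eq:flow}, we see that $g(t)$ converges at the stated rate to an admissible hyperbolic metric $g_\infty$. By Corollary~\ref{cor:rigid}(ii), the natural map is an isometry from $h$ to $g_\infty$. This completes the proof of Theorem~\ref{thm:main}.

\subsection{Proof of Corollary~\ref{cor:cc}}

The metric $h_c$ has infinite volume and bounded geometry outside rank two cusps. It suffices to show that $g_0$ is admissible after $h_c$ has been changed by an isotopy.

At a conformally compact end, $x^2E$ extends smoothly to the boundary, and the volume element is of order $x^{-3}$. So the assumption $E\in L^2$ forces $|E|=O(x^2)$. In particular the sectional curvature tends to $-1$. Given a metric $\gamma_0$ in the class $c$, there are then collar coordinates in which $g_0=x^{-2}(dx^2+\gamma_x)$ \cite{GL}. Let $\dot\gamma$ be the derivative of $\gamma_x$ at $x=0$. The tangential part of $E$ equals $\frac1{2x}\big(\dot\gamma+(\tr\dot\gamma)\gamma_0\big)+O(1)$, so $\dot\gamma=0$. The metric $h_c$ has the same normal form, with the same $\gamma_0$. Identify the two collars through these coordinates. Then $|\nabla^j(g_0-h_c)|=O(x^2)$ for all $j$, which is bounded and square integrable.

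At a toral end, identify the two model cusps by an affine map of the cross-sections. Then $g_0$ is bilipschitz to $h_c$, with bounded derivatives, on a set of finite volume. So $g_0$ is admissible, and Theorem~\ref{thm:main} applies.\qed

\end{document}
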